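\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsfonts,amsthm,indentfirst}
\usepackage{geometry}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\FF{\mathbb F}
\def\cd{\operatorname{cd}}
\def\Lk{\operatorname{Lk}}
\def\coker{\operatorname{coker}}
\def\wt{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\sloppy
\hfill{20J05, 20F67, 20F55 (MSC2020)}

\begin{center}
{\Large
Divisibility in group cohomology\\ with group ring coefficients}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a torsion-free hyperbolic group~$G$ such that
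$H^3(G;\ZZ G)$ is divisible and contains~$\QQ$.
Its cohomological dimension is three over~$\QQ$ and two over~$\FF_p$
for every prime~$p$.
We also construct a three-dimensional duality group whose dualizing
module is not free abelian.
The first example rests on Gubarev's method of inverting infinitely
many elements of a ring by finitely many relations.

{\it Keywords}:
cohomological dimension, duality group, hyperbolic group,
finitely presented ring.
\end{abstract}

\section{Introduction}

This paper answers three questions about the abelian groups
$H^n(G;\ZZ G)$, where $G$ has a finite classifying space.
The first asks whether these groups are free modulo torsion.
The second asks whether the rational cohomological dimension of~$G$
is bounded by its dimension over some finite field.
The third asks whether dualizing modules are free abelian.
All three answers are negative.

A group is of type~F if it is the fundamental group of a finite
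aspherical complex~$Y$.
In this case $H^*(G;\ZZ G)$ is the cohomology with compact supports
$H^*_c(\wt Y)$ of the universal cover.
The cohomological dimension $\cd_\Lambda G$ over a nonzero commutative
ring~$\Lambda$ is the largest~$n$ with $H^n(G;\Lambda G)\neq0$;
see~\cite[Chapter~VIII]{Br}.
Torsion-free hyperbolic groups are of type~F.

\begin{question}\label{q:free}
Let~$G$ be of type~F. Is the quotient of $H^n(G;\ZZ G)$ by its torsion
subgroup free abelian for every~$n$?
\end{question}

\begin{question}\label{q:cd}
Let~$G$ be of type~F. Does the inequality
$\cd_\QQ G\leq\cd_{\FF_p}G$ hold for at least one prime~$p$?
\end{question}

R.~Geoghegan and M.~Mihalik~\cite{GM} showed that the property in
Question~\ref{q:free} is equivalent to the semistability of the
homology of~$\wt Y$ at infinity; see also~\cite{Ge}.
For $n=2$, it is the subject of a problem usually attributed to H.~Hopf.
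Torsion does occur in higher degrees: M.~Bestvina and G.~Mess~\cite{BM}
found torsion-free subgroups of Coxeter groups with
$\cd_\QQ G=2$ and $\cd_{\FF_2}G=3$.

For a subgroup~$G$ of finite index in a finitely generated Coxeter group,
$H^n(G;\ZZ G)$ is a direct sum of finitely generated abelian groups,
by a formula of M.~Davis~\cite{Da98}.
Both questions therefore have positive answers for the torsion-free
groups of this class.
Their dimensions over different rings were compared by
A.~Dranishnikov~\cite{Dr97} and by W.~Dicks and I.~Leary~\cite{DL}.

\begin{theorem}\label{thm:hyp}
There exists a torsion-free hyperbolic group~$G$ with a finite
three-dimensional classifying space such that $H^3(G;\ZZ G)$
is divisible and has a direct summand isomorphic to~$\QQ$.
Moreover, $\cd_\QQ G=3$ and $\cd_{\FF_p}G=2$ for every prime~$p$.
\end{theorem}

Hence Questions~\ref{q:free} and~\ref{q:cd} have negative answers
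even for hyperbolic groups.
The dimensions are the smallest possible for Question~\ref{q:cd},
since a torsion-free group with $\cd_{\FF_p}G\leq1$ is free~\cite{Du}.
By the formulas of~\cite{BM}, the boundary~$\partial G$ is a
two-dimensional compactum whose second \v Cech cohomology group
contains~$\QQ$ and whose dimension over every~$\FF_p$ is one.

Duality groups were introduced by R.~Bieri and B.~Eckmann~\cite{BE}
in 1973.
A group of type~F is a duality group of dimension~$n$ if and only if
$H^j(G;\ZZ G)=0$ for $j\neq n$ and $H^n(G;\ZZ G)$ is torsion-free
\cite[\S~VIII.10]{Br}.
The latter group is called the dualizing module.

\begin{question}\label{q:dual}
Is the dualizing module of every duality group a free abelian group?
\end{question}

This is a long-standing question of the theory.
The answer is positive in the classical cases, such as torsion-free
arithmetic groups~\cite{BS} and torsion-free subgroups of finite index
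in mapping class groups~\cite{Ha}, where the dualizing module is the
reduced homology of a wedge of spheres.

\begin{theorem}\label{thm:dual}
There exists a three-dimensional duality group of type~F whose dualizing
module is isomorphic, as an abelian group, to the direct sum of countably
many copies of $\ZZ\oplus\ZZ[1/2]$.
\end{theorem}

The group $\ZZ[1/2]$ does not embed in a free abelian group,
so Theorem~\ref{thm:dual} settles Question~\ref{q:dual}.
We know of no earlier counterexample to any of the three questions.

The proof of Theorem~\ref{thm:hyp} starts from an idea of
V.~Gubarev~\cite{Gu}.
To obtain a finitely presented algebra with a non-nil Jacobson radical,
he places infinitely many polynomials on the diagonal of one recursively
defined element and then inverts this element.
We do the same with the positive integers and obtain a finitely presented
ring containing~$\QQ$.
(Such rings can also be approached through the embedding theorem of
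V.~Belyaev~\cite{Be}.)
The constructions of K.~Mihailova~\cite{Mi} and E.~Rips~\cite{Ri}
turn this ring into a finitely presented module over a hyperbolic group.
The reflection group trick of Davis~\cite{Da83,Da}
then carries the module into $H^3(G;\ZZ G)$.
For Theorem~\ref{thm:dual}, we apply the same transfer to the module
$\ZZ[1/2]$ over the infinite cyclic group.

\section{Preliminaries}\label{sec:prelim}

We recall the reflection group trick in the form needed below.
Let~$K$ be a finite connected aspherical complex of dimension at most two,
and put $\pi=\pi_1(K)$.
Let~$L$ be a finite two-dimensional flag simplicial complex with a map
$f\colon L\to K$.
After a homotopy, $f$ is cellular on the barycentric subdivision of~$L$.
Its mapping cylinder~$X$ is a finite aspherical complex of dimension three,
which contains this subdivision as a subcomplex.

Let $\wt X$ be the universal cover of~$X$, and let $\wt K$ and $\wt L$
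be the preimages of $K$ and~$L$ in it.
Then $\wt L$ is a locally finite flag complex, and $\pi$ acts freely on
its vertex set~$\Omega$.
We identify simplices of~$\wt L$ with subsets of~$\Omega$ and allow the
empty simplex.
Denote by~$W$ the right-angled Coxeter group generated by the involutions
$s\in\Omega$, in which adjacent vertices commute.
For a simplex~$\tau$, the subgroup $W_\tau=\langle\tau\rangle$ is finite.

For a cell~$e$ of~$\wt X$, define a simplex~$\tau(e)$ as follows.
If~$e$ is a barycentric simplex of~$\wt L$ given by a chain
$\sigma_0\subset\ldots\subset\sigma_k$ of nonempty simplices,
then $\tau(e)=\sigma_0$.
Otherwise, $\tau(e)=\varnothing$.
Let~$Z$ be the quotient of $W\times\wt X$ in which $(w,x)$ is identified
with $(ws,x)$ whenever $x\in e$ and $s\in\tau(e)$.
The cells of~$Z$ are the pairs $(wW_{\tau(e)},e)$.
By the theorem of Davis, $Z$ is contractible~\cite[\S~11.1]{Da}.

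The group $\Gamma=W\rtimes\pi$ acts on~$Z$ with finitely many orbits
of cells, and the cell stabilizers are the conjugates of the
groups~$W_{\tau(e)}$.
Consider the homomorphism $\Gamma\to(\ZZ/2)^{\Omega/\pi}$ that is trivial
on~$\pi$ and sends $s\in\Omega$ to the basis element indexed by its orbit.
It is injective on each~$W_\tau$, because the vertices of a simplex have
distinct images in~$L$.
Its kernel, which we denote by $G=G(L,f)$, has finite index in~$\Gamma$
and acts freely on~$Z$.
Thus $Z/G$ is a finite three-dimensional classifying space for~$G$, and
$H^*(G;\ZZ G)=H^*_c(Z)$.

Let~$\ell$ be the word length on~$W$ and put
$\tau(w)=\{s\in\Omega\mid\ell(ws)<\ell(w)\}$.
The set~$\tau(w)$ is a simplex.
For every simplex~$\tau$, the coset $wW_\tau$ has a unique longest element,
and this element is~$w$ if and only if $\tau\subseteq\tau(w)$
\cite[Chapter~4]{Da}.
Denote by~$\wt L_\tau$ the full subcomplex of~$\wt L$ on the vertices
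outside~$\tau$.

The next lemma is the formula of~\cite{Da98,DDJO}.
We include the proof, since our chamber~$\wt X$ is not compact.

\begin{lemma}\label{lem:davis}
For $G=G(L,f)$, there is an isomorphism of graded abelian groups
$$
H^*(G;\ZZ G)\cong\bigoplus_{w\in W}H^*_c(\wt X,\wt L_{\tau(w)}).
$$
\end{lemma}

\begin{proof}
For a simplex~$\tau$, let~$N_\tau$ be the subcomplex of~$\wt X$
formed by the cells~$e$ with $\tau(e)\not\subseteq\tau$.
It is the order complex of the poset of simplices
$\sigma\not\subseteq\tau$.
The map $\sigma\mapsto\sigma\setminus\tau$ of this poset preserves
inclusions, sends each simplex to one of its faces, and moves only
finitely many simplices.
It gives a proper deformation retraction of~$N_\tau$ onto~$\wt L_\tau$.
Hence the complex $A_w=C^*_c(\wt X,N_{\tau(w)})$ computes the summand
indexed by~$w$.
It has a basis consisting of the indicators~$e^*$ of the cells with
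$\tau(e)\subseteq\tau(w)$.

For $\varphi\in A_w$, let $\Phi_w(\varphi)$ be the cochain on~$Z$
that equals~$\varphi$ on each chamber $w'\times\wt X$ with
$w'\in wW_{\tau(w)}$ and vanishes on the other chambers.
These prescriptions agree on common cells.
Indeed, if $\varphi(e)\neq0$, then $\tau(e)\subseteq\tau(w)$,
so $wW_{\tau(w)}$ is a union of cosets of~$W_{\tau(e)}$.
The cochain $\Phi_w(\varphi)$ has finite support.
Since coboundaries are computed chamber by chamber, $\Phi_w$ commutes
with the coboundary.

Represent each coset by its longest element.
Then the cells of~$Z$ correspond bijectively to the pairs $(w,e)$ with
$\tau(e)\subseteq\tau(w)$.
As~$w$ is the longest element of $wW_{\tau(w)}$, the cochain $\Phi_w(e^*)$
is the indicator of $(w,e)$ plus indicators of cells $(w',e)$ with
$\ell(w')<\ell(w)$.
Therefore the map $\sum_w\Phi_w\colon\bigoplus_wA_w\to C^*_c(Z)$
is unitriangular with respect to length, and so is an isomorphism
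of complexes.
\end{proof}

The projection $\wt X\to\wt K$ is a proper homotopy equivalence.
Let $P\subseteq\wt L$ be a subcomplex such that
$f^*\colon H^j_c(\wt K)\to H^j_c(P)$ is injective for all~$j$.
The exact sequence of the pair then gives
\begin{equation}\label{eq:cone}
H^{j+1}_c(\wt X,P)\cong
\coker\bigl(f^*\colon H^j_c(\wt K)\to H^j_c(P)\bigr),\quad j\geq-1.
\end{equation}

\begin{lemma}\label{lem:real}
Suppose that~$K$ is the complex of a finite presentation of~$\pi$.
Let $\alpha\colon(\ZZ\pi)^n\to(\ZZ\pi)^m$, $m\geq1$, be a homomorphism
of right modules.
There exist a finite two-dimensional polyhedron $L\supseteq K$
and a retraction $f\colon L\to K$ such that
$f^*\colon H^j_c(\wt K)\to H^j_c(\wt L)$ is split injective for all~$j$.
Its cokernel is $\ker\alpha$ for $j=1$, is $\coker\alpha$ for $j=2$,
and is zero otherwise.
\end{lemma}

\begin{proof}
The map~$\alpha$ is left multiplication of columns by a matrix~$(a_{ik})$.
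Write each~$a_{ik}$ as a sum of terms $\pm g$, $g\in\pi$, and represent
the elements~$g$ by edge loops in~$K$.
Attach loops $y_1,\ldots,y_n$ to the vertex of~$K$.
For each $i\leq m$, attach a two-cell~$e_i$ along the product of the loops
$gy_k^{\pm1}g^{-1}$, taken over all~$k$ and all terms $\pm g$ of~$a_{ik}$.
The result is a presentation complex~$L$, which can be triangulated.
Collapsing the loops~$y_k$ makes every attaching loop null-homotopic in~$K$,
so this collapse extends to a retraction $f\colon L\to K$.

The cellular chain complex of $(\wt L,\wt K)$ is a complex of free left
$\ZZ\pi$-modules with bases $\{y_k\}$ in degree one and $\{e_i\}$
in degree two, and $\partial e_i=\sum_ka_{ik}y_k$.
The complex $C^*_c(\wt L,\wt K)$ is its $\ZZ\pi$-dual, that is,
the map~$\alpha$ placed in degrees one and two.
Finally, the retraction gives
$H^j_c(\wt L)\cong f^*H^j_c(\wt K)\oplus H^j_c(\wt L,\wt K)$.
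\end{proof}

\section{Hyperbolic groups and divisible modules}\label{sec:hyp}

By Lemma~\ref{lem:real}, we need a nonzero finitely presented module
that is divisible by all primes at once.
Adding one relation for each prime is not allowed.
Instead, we invert a single operator which has every positive integer
as an eigenvalue.

\begin{definition}\label{d:ring}
Let~$B$ be the unital ring with generators $S,T,D,R,U,V$ and relations
\begin{equation}\label{eq:rel}
TS=1,\quad D=E+S(D+1)T,\quad RD=DR=1,\quad UEV=1,
\end{equation}
where $E=1-ST$.
\end{definition}

The first three relations are those of the algebra~$B_\Phi$
from~\cite[\S~4]{Gu} for the single pair $\Phi=((1,1))$,
taken over~$\ZZ$ and without the generator~$\theta$.
The last relation transfers divisibility from the idempotent~$E$
to the identity.

\begin{lemma}\label{lem:ring}
The ring~$B$ is nonzero, and every positive integer is invertible in it.
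\end{lemma}

\begin{proof}
Let $Q=\bigoplus_{n\geq0}Q_n$, where the~$Q_n$ are copies of one
$\QQ$-vector space of countably infinite dimension.
Let~$S$ identify $Q_n$ with~$Q_{n+1}$, and let~$T$ be the inverse
shift, with $TQ_0=0$.
Then $TS=1$, and~$E$ is the projection onto~$Q_0$.
Let $D$ and~$R$ act on~$Q_n$ as the scalars $n+1$ and $(n+1)^{-1}$.
The operator $E+S(D+1)T$ acts as~$1$ on~$Q_0$ and as $n+1$ on~$Q_n$
for $n\geq1$, so it equals~$D$.
Finally, choose an isomorphism $V\colon Q\to Q_0$ and put $U=V^{-1}E$.
All relations~\eqref{eq:rel} hold, and hence $B\neq0$.

In~$B$, the relation $TS=1$ implies $E^2=E$ and $ES=TE=0$.
The second relation then gives $DE=E$ and $DS=S(D+1)$.
Consequently, for $n\geq0$,
$$
DS^nE=S^n(D+n)E=(n+1)S^nE.
$$
Multiplying by $UT^nR$ on the left and by~$V$ on the right, we get
$1=UEV=(n+1)UT^nRS^nEV$.
\end{proof}

\begin{proposition}\label{p:module}
There exist a hyperbolic group~$\pi$ with a finite aspherical presentation
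complex and a finitely presented right $\ZZ\pi$-module~$M$
whose additive group is a nonzero $\QQ$-vector space.
\end{proposition}

\begin{proof}
Put $M=M_2(B)$. By Lemma~\ref{lem:ring}, it is a nonzero $\QQ$-algebra.
It is a finitely presented ring: adjoin to the presentation of~$B$
a system of matrix units~$e_{ij}$ commuting with the generators.
As a ring, it is generated by the invertible elements $1+e_{21}$ and
$1+be_{12}$, where $b\in\{1,S,T,D,R,U,V\}$.
Hence $M=\ZZ F/I$ for a free group~$F$ of finite rank.
Since $\ZZ F$ is a finitely generated ring and~$M$ is finitely presented,
$I$ is finitely generated as a two-sided ideal.

Let $F\times F$ act on $\ZZ F$ by $x\cdot(g,h)=g^{-1}xh$.
Then~$I$ is a finitely generated submodule, and $\ZZ F$ is the permutation
module on the cosets of the diagonal subgroup.

By the theorem of Rips~\cite{Ri}, there is an epimorphism
$\pi\to F\times F$ with finitely generated kernel, where~$\pi$ has a finite
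$C'(1/6)$ presentation in which no relator is a proper power.
The group~$\pi$ is hyperbolic, and its presentation complex is aspherical.
The preimage of the diagonal in~$\pi$ is generated by finitely many elements
$h_1,\ldots,h_r$.
Therefore $\ZZ F\cong\ZZ\pi/\sum_i(h_i-1)\ZZ\pi$ is a finitely presented
$\ZZ\pi$-module, and so is its quotient~$M$.
\end{proof}

A flag complex is called flag-no-square if every cycle of length four
in its one-skeleton has a diagonal.
Every finite two-dimensional simplicial complex has a flag-no-square
subdivision~\cite{Dr99,PS}.

\begin{lemma}\label{lem:hyp}
If~$\pi$ is an infinite hyperbolic group and~$L$ is flag-no-square,
then $G(L,f)$ is hyperbolic.
\end{lemma}

\begin{proof}
Let~$C$ be the Cayley graph of~$W$ with respect to~$\Omega$.
It is the one-skeleton of the Davis cube complex of~$W$, a simply connected
three-dimensional complex with all vertex links isomorphic to~$\wt L$.
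Replace the cubes by regular hyperbolic cubes of a fixed small edge length.
By Gromov's no-square criterion (see~\cite[Chapter~12 and Appendix~I]{Da}),
the corresponding piecewise spherical metric on~$L$ is CAT(1).
The same then holds for the covering~$\wt L$.
Thus the cube complex is CAT($-1$), and the graph~$C$ is hyperbolic.

We claim that each edge of~$C$ lies in only finitely many embedded circuits
of a given length~$n$.
Let~$s$ be the label of the edge, and let~$\Omega_0$ be the set of labels
of such a circuit.
The subgroup $\langle\Omega_0\rangle$ is the free product of the subgroups
generated by the components of the full subcomplex of~$\wt L$ on~$\Omega_0$.
An embedded circuit in the Cayley graph of a free product uses the generators
of only one factor.
So this subcomplex is connected, and~$\Omega_0$ lies in the ball of radius~$n$
about~$s$ in~$\wt L$.
This ball is finite, which proves the claim.

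The group $\Gamma=W\rtimes\pi$ acts on~$C$ transitively on vertices,
with vertex stabilizer~$\pi$.
Since~$\pi$ acts freely on~$\Omega$ with finitely many orbits, there are
finitely many orbits of edges, and the edge stabilizers have order two.
Together with the two properties of~$C$ proved above, this is Bowditch's
definition of a group hyperbolic relative to~$\pi$~\cite{Bo}.
A group hyperbolic relative to a hyperbolic subgroup is itself
hyperbolic~\cite[Corollary~2.41]{Os}.
It remains to recall that $G(L,f)$ has finite index in~$\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Take $\pi$ and~$M$ from Proposition~\ref{p:module}, and let~$K$ be the
presentation complex of~$\pi$.
Write $M=\coker\alpha$ and choose $f\colon L\to K$ by Lemma~\ref{lem:real}.
Give~$L$ a flag-no-square triangulation and put $G=G(L,f)$.
This group has a finite three-dimensional classifying space.
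In particular, it is torsion-free, and it is hyperbolic by
Lemma~\ref{lem:hyp}.

By~\eqref{eq:cone}, we have $H^3_c(\wt X,\wt L)\cong M$.
For every simplex~$\tau$, the sequence
$$
H^3_c(\wt X,\wt L)\to H^3_c(\wt X,\wt L_\tau)\to H^3_c(\wt L,\wt L_\tau)
$$
is exact, and its last term is zero because $\dim\wt L=2$.
Lemma~\ref{lem:davis} now shows that $H^3(G;\ZZ G)$ is a direct sum of
quotients of~$M$, so it is divisible.
The summand indexed by $w=1$ is~$M$ itself, and it has~$\QQ$
as a direct summand.

Cohomology in the top degree is right exact. Hence
$H^3(G;\Lambda G)\cong H^3(G;\ZZ G)\otimes\Lambda$
for every commutative ring~$\Lambda$.
This group is nonzero for $\Lambda=\QQ$ and zero for $\Lambda=\FF_p$.
Thus $\cd_\QQ G=3$ and $\cd_{\FF_p}G\leq2$.
Since~$G$ is torsion-free and not free, $\cd_{\FF_p}G=2$ by~\cite{Du}.
\end{proof}

By the K\"unneth formula, the direct power~$G^n$ has dimension~$3n$
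over~$\QQ$ and~$2n$ over every~$\FF_p$.
So, for groups of type~F, the gap in Question~\ref{q:cd} can be
arbitrarily large for all primes simultaneously.

\section{Duality groups}\label{sec:dual}

For a duality group, every summand in Lemma~\ref{lem:davis} must be
torsion-free and concentrated in one degree.
We achieve this by taking an injective map~$\alpha$ and doubling the vertices
of the resulting complex.
The doubling goes back to M.~Davis and T.~Januszkiewicz~\cite{DJ}.
The condition on links used below is the local part of the
Cohen--Macaulay criterion of N.~Brady and J.~Meier~\cite{BrM}
for right-angled Artin groups.

Let~$K$ be the circle and $\pi=\langle t\rangle$.
Apply the construction of Lemma~\ref{lem:real} to the multiplication
by $t-2$ on~$\ZZ\pi$.
It gives the complex~$P$ of the presentation
$\langle t,y\mid tyt^{-1}y^{-2}\rangle$ and a retraction $f_0\colon P\to K$.
The multiplication by $t-2$ is injective and has cokernel~$\ZZ[1/2]$.
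Therefore $f_0^*\colon H^j_c(\wt K)\to H^j_c(\wt P)$ is an isomorphism for
$j\neq2$, and is split injective with cokernel~$\ZZ[1/2]$ for $j=2$.
Here~$\wt P$ is the infinite cyclic cover determined by~$f_0$.

The space~$P$ is the mapping torus of the double covering of a circle.
Each of its points has a neighbourhood homeomorphic to a plane or to the
product of an open tripod and a line.
Fix a flag triangulation of~$P$.
Then the link of a vertex of~$\wt P$ is a nonempty connected graph,
the link of an edge is a nonempty finite set, and the link of a triangle
is empty.
Consequently, for every nonempty simplex~$\sigma$ with $|\sigma|$ vertices,
\begin{equation}\label{eq:links}
\wt H^{\,j-|\sigma|}(\Lk\sigma)\ \text{ is zero for $j\neq2$
and free abelian for $j=2$.}
\end{equation}
As usual, the reduced cohomology of the empty complex is~$\ZZ$
in degree~$-1$.

\begin{definition}
Let~$L$ be the complex with two vertices over each vertex of~$P$,
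in which a set of vertices is a simplex if it projects bijectively
onto a simplex of~$P$.
Denote the projection by $q\colon L\to P$ and put $f=f_0q$.
\end{definition}

The complex~$L$ is flag and two-dimensional, and~$\wt L$ is obtained
from~$\wt P$ by the same doubling.

\begin{lemma}\label{lem:double}
For every simplex~$\tau$ of~$\wt L$, including the empty one, the map
$q^*\colon H^j_c(\wt P)\to H^j_c(\wt L_\tau)$ is an isomorphism for $j\neq2$.
For $j=2$, it is split injective, and its cokernel is free abelian
of countably infinite rank.
\end{lemma}

\begin{proof}
The simplex~$\tau$ contains at most one vertex over each vertex~$v$ of~$\wt P$.
So we may choose a vertex~$v^+$ of~$\wt L_\tau$ over~$v$.
Let~$\Delta$ be the set of those~$v$ over which~$\wt L_\tau$ has a second
vertex~$v^-$. It omits at most three vertices of~$\wt P$.
For $v\in\Delta$, put $d_v=v^--v^+$.

Write oriented simplices as exterior products of their vertices.
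The chain complex of~$\wt L_\tau$ has a basis consisting of the products
$$
d_{v_1}\wedge\ldots\wedge d_{v_r}\wedge u_1^+\wedge\ldots\wedge u_k^+,
$$
where $\sigma=\{v_1,\ldots,v_r\}\subseteq\Delta$ and
$\{u_1,\ldots,u_k\}$ are disjoint sets whose union is a nonempty simplex
of~$\wt P$.
Each~$d_v$ has augmentation zero, so the products with a fixed~$\sigma$
span a subcomplex.
For $\sigma=\varnothing$, this subcomplex is $C_*(\wt P)$.
For $\sigma\neq\varnothing$, it is the augmented chain complex
of~$\Lk\sigma$, shifted by~$|\sigma|$.
The projection~$q$ is the identity on the first subcomplex and zero
on the others.

The change of basis takes place separately in the finite set of simplices
over each simplex of~$\wt P$.
It thus applies to finitely supported cochains as well, and we obtain
$$
H^j_c(\wt L_\tau)\cong q^*H^j_c(\wt P)\oplus
\bigoplus_{\varnothing\neq\sigma\subseteq\Delta}
\wt H^{\,j-|\sigma|}(\Lk\sigma),
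$$
where~$q^*$ is injective and~$\sigma$ runs over simplices of~$\wt P$.
Now apply~\eqref{eq:links}.
The rank is infinite because each triangle with vertices in~$\Delta$
contributes a copy of~$\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Put $G=G(L,f)$ and fix a simplex~$\tau$ of~$\wt L$.
The map $f^*\colon H^j_c(\wt K)\to H^j_c(\wt L_\tau)$ is the composition of
the split injections $f_0^*$ and~$q^*$.
Its cokernel is the direct sum of their cokernels.
By~\eqref{eq:cone} and Lemma~\ref{lem:double}, the group
$H^j_c(\wt X,\wt L_\tau)$ is zero for $j\neq3$.
For $j=3$, it is the direct sum of~$\ZZ[1/2]$ and a free abelian group
of countably infinite rank.

The group~$W$ is countably infinite.
By Lemma~\ref{lem:davis}, $H^j(G;\ZZ G)=0$ for $j\neq3$, and
$H^3(G;\ZZ G)$ is the direct sum of countably many copies of
$\ZZ\oplus\ZZ[1/2]$.
This group is torsion-free and~$G$ is of type~F.
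Hence~$G$ is a duality group of dimension three with the required
dualizing module.
\end{proof}

Both examples concern degree three.
They do not decide Hopf's problem on $H^2(G;\ZZ G)$, and they leave
Question~\ref{q:dual} open in dimension two.

\end{document}
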